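\documentclass[11pt,a4paper]{article}
\title{\bf Stochastic flows driven by fractional Brownian motion\\
with Lipschitz and Sobolev coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\d{\textup{d}}
\def\ch{{\bf 1}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\HH{\mathcal{H}}
\def\Leb{\textup{Leb}}
\def\Lip{\textup{Lip}}
\def\div{\textup{div}}
\def\fin{\hfill$\square$\medskip}
\newcommand{\ra}{\rightarrow}
\newcommand{\ee}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $\d X_t=\sum_{j=1}^mA_j(X_t)\,\d B^j_t+A_0(X_t)\,\d t$
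on $\R^d$, where $B$ is a fractional Brownian motion of index $H$, without any
non-degeneracy assumption. Young and rough path theory require about $1/H$
derivatives of the $A_j$. We show that the true threshold is
$\max\{1,1/(2H)\}$. For $H>1/2$ and Lipschitz coefficients, almost surely there
is exactly one solution from every point, and the solutions form a flow of
homeomorphisms which leaves the Lebesgue measure quasi-invariant. For
$1/4<H\leq1/2$ we construct such a flow when $A_j\in C_b^\gamma$ with
$\gamma>1/(2H)$, and we show that this exponent cannot be lowered. For $H>1/2$ we
also obtain a unique flow of DiPerna--Lions type for bounded fields with bounded
divergence such that $A_0\in W^{1,1}_{\rm loc}$ and $A_j\in W^{1,1/H}_{\rm loc}$.
The proofs rest on a forward-backward decomposition of fractional Brownian
motion, by which integrals along a flow satisfy the same Gaussian bounds as
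integrals of deterministic functions.
\end{abstract}

\section{Introduction}

Given vector fields $A_0,A_1,\ldots,A_m$ on $\R^d$ and a fractional Brownian
motion (fBm) $B=(B^1,\ldots,B^m)$ with independent coordinates and Hurst index
$H\in\,]1/4,1[$, we study the stochastic differential equation
\begin{equation}\label{SDE}
\d X_t=\sum_{j=1}^mA_j(X_t)\,\d B^j_t+A_0(X_t)\,\d t,\qquad t\in[0,T].
\end{equation}
No ellipticity or bracket condition is imposed. We ask how many derivatives the
coefficients must have for \eqref{SDE} to generate a flow, and whether this flow
leaves the Lebesgue measure $\Leb_d$ quasi-invariant.

For It\^o equations driven by Brownian motion, one derivative is enough.
Lipschitz coefficients give a flow of homeomorphisms \cite{Kunita}, which is
weakly differentiable \cite{BH}. For ordinary differential equations with bounded
divergence, the derivative may be merely integrable, or even a measure, if one
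asks for a flow defined almost everywhere \cite{DL,Ambrosio}. The Lagrangian
approach to this theory, due to Crippa and De Lellis \cite{CDL}, was carried over
to It\^o equations by X.~Zhang \cite{Zhang} and by Fang, Luo and Thalmaier
\cite{FLT}; see also \cite{CJ}. The paper \cite{FLT} is our starting point. There,
an {\it a priori} $L^p$ bound on the density of the push-forward measure yields
both quasi-invariance for Lipschitz coefficients and the existence of flows for
Sobolev coefficients.

These stochastic results depend on It\^o's isometry: an adapted integrand costs no
more than a deterministic one, however irregular it is. This fails for
$H\neq1/2$. If $u$ equals, on each of $n$ equal steps, the sign of the preceding
increment of $B^1$, then the mean of $\int u\,\d B^1$ has size $n^{1-H}$.
Equation \eqref{SDE} is therefore solved pathwise, by Young integration when
$H>1/2$ \cite{Lyons94,NR} and by rough paths when $1/4<H\leq1/2$
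\cite{Lyons98,CQ,FV}. Uniqueness then requires about $1/H$ derivatives, and
Davie \cite{Davie} showed that this cannot be improved for general driving paths
of the same regularity.

Apart from commuting vector fields, the improvements known to us for $H\neq1/2$
use non-degeneracy of the noise. Under uniform ellipticity, Matsuda and Mayorcas
\cite{MM} proved pathwise uniqueness for $H>1/3$ and H\"older exponent
$\gamma>\max\{1/(2H),1/H-1\}$. For non-degenerate noise and singular drifts, see
\cite{CG,DG,HL,HR}. For degenerate equations, Sobolev regularity has been reached
for the drift, with smooth $A_1,\ldots,A_m$ \cite{GLN}. To our knowledge it has
remained open, for every $H>1/2$, whether Lipschitz coefficients imply uniqueness.

The aim of this paper is to determine the regularity threshold for \eqref{SDE}
and to extend the programme of \cite{FLT} to it. We call {\it Sobolev flow} a
continuous map $(s,t,x)\mapsto X_{s,t}(x)$ from $[0,T]^2\times\R^d$ to $\R^d$ such
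that $X_{s,s}={\rm id}$, $X_{r,t}\circ X_{s,r}=X_{s,t}$ for all $r,s,t$, and
\[
\sup_{s,t}\int_{B(R)}|\nabla X_{s,t}|^q\,\d x<\infty\quad\mbox{for all }q,R<\infty,
\]
where $B(R)$ is the ball of radius $R$ centered at $0$. The maps $X_{s,t}$ are then
homeomorphisms, locally H\"older continuous of every order less than $1$, and they
leave $\Leb_d$ quasi-invariant (Lemma \ref{flow}). We write $X_t=X_{0,t}$. Our
first result is It\^o's theorem for fBm.

\begin{theorem}\label{thA}
Let $1/2<H<1$ and let $A_0,\ldots,A_m$ be globally Lipschitz. Almost surely, for
every initial time $s$ and every initial point $x$, equation \eqref{SDE} has
exactly one solution $X_{s,t}(x)$ in the sense of Young, and these solutions form
a Sobolev flow. In particular $X_t$ leaves $\Leb_d$ quasi-invariant.
\end{theorem}

A Young solution is a path, H\"older continuous of some order greater than $1-H$,
which satisfies the integral equation; it is not assumed to be adapted. The
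Lipschitz condition cannot be replaced by a H\"older condition. Indeed, for
$d=m=1$, $A_0=0$ and $A_1(x)=|x|^\gamma$ with $1/2\leq\gamma<1$, both $0$ and
${\rm sgn}(B_t)((1-\gamma)|B_t|)^{1/(1-\gamma)}$ are solutions.

Let $\Lip^\gamma$ be the space of fields with bounded derivatives up to order
$k=\lceil\gamma\rceil-1$, those of order $k$ being H\"older of order $\gamma-k$.
Thus $\Lip^1$ consists of the bounded Lipschitz fields. ``Smooth'' will mean
bounded with bounded derivatives of all orders. For $H\leq1/2$ and smooth
coefficients, \eqref{SDE} is understood as a rough differential equation driven by
the canonical lift of $B$; for $H=1/2$ this is the Stratonovich equation.

\begin{theorem}\label{thB}
Let $1/4<H\leq1/2$, $A_0\in\Lip^1$ and $A_1,\ldots,A_m\in\Lip^\gamma$, where
$\gamma>1/(2H)$; if $H=1/2$, the value $\gamma=1$ is also allowed.
\begin{enumerate}
\item[\rm(i)] There is a random Sobolev flow $X$ with the following property. If
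smooth coefficients $A_j^n$ converge uniformly to $A_j$ and stay bounded in the
above spaces, then their flows converge to $X$, locally uniformly in probability.
\item[\rm(ii)] $X$ is also the limit, in the same sense, of the flows of the ordinary
differential equations obtained by replacing $B$ with the $C^1$ processes $B^\ee$
defined in \eqref{Beps}.
\item[\rm(iii)] If $A_0,\ldots,A_m\in\Lip^\gamma$ with $\gamma>1/H-1$, then almost
surely the rough differential equation \eqref{SDE} has exactly one solution from
every initial point, and it is given by $X$.
\end{enumerate}
\end{theorem}

Thus half of the classical regularity suffices. For $H$ close to $1/4$, two
derivatives replace four. When $\gamma\leq1/H-1$, rough path theory does not even
define the integral in \eqref{SDE}, and (i)--(ii) are our definition of the
solution. The exponent $1/(2H)$ is optimal.

\begin{theorem}\label{thC}
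Let $1/4<H<1/2$, $1<\gamma<1/(2H)$, $d=4$ and $m=3$. There are smooth coefficients
$A_j^n$, bounded in $\Lip^\gamma$ and uniformly convergent, points $x_n\ra0$, and
$t,c>0$, such that the corresponding flows satisfy
$\P\big(|X^n_t(x_n)-X^n_t(0)|\geq c\big)\geq1/2$ for all large $n$.
\end{theorem}

These three theorems are proved in Section 4. Section 5 is devoted to the
following result, in which the notion of solution is that of Definition \ref{def}.

\begin{theorem}\label{thD}
Let $1/2<H<1$. Let $A_0,\ldots,A_m$ be bounded and have bounded divergence, with
\[
A_0\in W^{1,1}_{\rm loc},\qquad A_1,\ldots,A_m\in W^{1,1/H}_{\rm loc}.
\]
Then there is a unique quasi-invariant flow solving \eqref{SDE}. It is the limit in
measure of the flows of the mollified coefficients.
\end{theorem}

The space $W^{1,1/H}$ joins the DiPerna--Lions space $W^{1,1}$ to the space
$W^{1,2}$ of It\^o equations. We do not claim that the exponent $1/H$ is optimal,
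and we leave open the case $\gamma=1/(2H)$, $H<1/2$, of Theorem \ref{thB}.

Let us describe the method. In Section 2 we write
\[
2\sin(\pi H)\,B=N^++N^-,
\]
where $N^+$ and $N^-$ are again fBms. The future increments of $N^+$ are
independent of the past of $B$, and the past increments of $N^-$ are independent
of the future of $B$. A trajectory of a flow can be computed from either of its
ends. Hence the integral of $f(X_t)$ against $N^+$ is a forward It\^o integral if
the initial point is fixed, and the integral against $N^-$ is a backward It\^o
integral if the final point is fixed. After integration over the initial point,
the two situations differ only by the Jacobian, whose logarithm is an integral of
the same kind. In Section 3 this gives $L^q$ bounds on the density and on the
derivative of the flow.

For reversible Markov processes, a decomposition into forward and backward
martingales is due to Lyons and Zheng \cite{LZ}. Playing Gaussian tails against a
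change of measure is familiar from the probabilistic proof of the
Carne--Varopoulos bound \cite{Peyre}. We have not seen the fractional decomposition
in the literature. For integrals $\int f(B)\,\d B$, the regularity thresholds that
follow from it were found by Matsuda and Perkowski \cite{MP} through stochastic
sewing. For smooth coefficients, moments of the derivative of the flow are due to
Cass, Litterer and Lyons \cite{CLL}. The step from a regular flow to uniqueness
follows Davie \cite{Davie} and Shaposhnikov \cite{Shap}.

By self-similarity we take $T=1$ from now on. We set $B^0_t=t$, and $[u]_\eta$
denotes the $\eta$-H\"older seminorm on $[0,1]$. All $\sigma$-fields are completed.

\section{Forward-backward estimate of the integral}

Put $\alpha=H-1/2$ and $\hat f(\xi)=\int e^{-i\xi t}f(t)\,\d t$. We write $h(D)$
for the Fourier multiplier with symbol $h$, and use principal values of powers.
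Let $I_\pm$ be the multipliers with symbols $(\pm i\xi)^{-\alpha}$, and set
\[
\|f\|_\HH^2=\|I_\pm f\|_{L^2(\R)}^2=\frac1{2\pi}\int|\hat f(\xi)|^2|\xi|^{1-2H}\,\d\xi .
\]
The Hardy--Littlewood--Sobolev inequality (see \cite{MMV}) and Plancherel's
theorem give
\begin{align}
\|f\|_\HH&\leq C\|f\|_{L^{1/H}}&&\mbox{if }H\geq1/2,\label{HLS}\\
\|f\|_\HH^2&=c_H\int_0^\infty\!\!\int_\R|f(r+\tau)-f(r)|^2\,\d r\ \tau^{2H-2}\,\d\tau
&&\mbox{if }H<1/2.\label{Gag}
\end{align}
Moreover, for $s<t$,
\begin{equation}\label{kernels}
I_+\ch_{[s,t]}(r)=\frac{(r-s)_+^\alpha-(r-t)_+^\alpha}{\Gamma(1+\alpha)},\qquad
I_-\ch_{[s,t]}(r)=\frac{(t-r)_+^\alpha-(s-r)_+^\alpha}{\Gamma(1+\alpha)}.
\end{equation}

Let $W$ be a two-sided Brownian motion in $\R^m$ and $W(f)=\int f\,\d W$. Following
\cite{MVN}, we realize $B$ by $B_t-B_s=W(I_-\ch_{[s,t]})$. This fixes the variance
of $B_1$, which only amounts to multiplying $A_1,\ldots,A_m$ by a constant. For
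$\ee\geq0$ define
\begin{equation}\label{Beps}
\psi_\ee(z)=\frac1{1+\ee z^{1-2\alpha}},\qquad
h(\xi)=(i\xi)^{-\alpha}\psi_\ee(i\xi),\qquad
B^\ee_t-B^\ee_s=W\big(\bar h(D)\ch_{[s,t]}\big),
\end{equation}
with $B_0^\ee=0$. For $\ee=0$ this is $B$ itself. If ${\rm Re}\,z\geq0$, then
$|\arg z^{1-2\alpha}|\leq(1-H)\pi<\pi$, so that
\begin{equation}\label{psi}
|\psi_\ee(z)|\leq C\big(1+\ee|z|^{1-2\alpha}\big)^{-1}.
\end{equation}
For $\ee>0$ it follows that $\int|h|^2(1+|\xi|^\theta)\,\d\xi<\infty$ for small
$\theta>0$. Thus $B^\ee$ is the primitive of a continuous stationary Gaussian
process, namely the velocity in a fractional Langevin equation \cite{Lutz}. This
smoothing is chosen because it preserves the following identity exactly.

The symbol $\bar h/h$ has modulus one and defines a real isometry of $L^2(\R)$.
Hence $\tilde W(f)=W\big((\bar h/h)(D)f\big)$ defines another two-sided Brownian
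motion $\tilde W$. Let $\F_t$ be generated by the increments of $W$ before $t$, and
$\G_t$ by the increments of $\tilde W$ after $t$. Define two fBms, vanishing at
time $0$, by
\[
N^+_t-N^+_s=W(I_+\ch_{[s,t]}),\qquad N^-_t-N^-_s=\tilde W(I_-\ch_{[s,t]}).
\]

\begin{lemma}\label{decomp}
For $\ee\geq0$ and $s<t$, the increment $B^\ee_t-B^\ee_s$ is both $\F_t$-measurable
and $\G_s$-measurable. Moreover
\begin{equation}\label{LZ}
2\sin(\pi H)\,B^\ee=N^++N^-.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} By \eqref{psi}, $\psi_\ee$ is bounded and holomorphic in the
right half-plane. By the Paley--Wiener theorem and \eqref{kernels},
$h(D)\ch_{[s,t]}$ vanishes before $s$. By reflection, $\bar h(D)\ch_{[s,t]}$
vanishes after $t$. Since
$B_t^\ee-B_s^\ee=W(\bar h(D)\ch_{[s,t]})=\tilde W(h(D)\ch_{[s,t]})$, the first claim
follows.

The increment of $N^++N^-$ is $W(g(D)\ch_{[s,t]})$, where
\[
g=(i\xi)^{-\alpha}+\frac{\bar h}{h}\,(-i\xi)^{-\alpha}
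=2\,\bar h\ {\rm Re}\,\frac{(-i\xi)^{-\alpha}}{h}.
\]
Now
\[
\frac{(-i\xi)^{-\alpha}}{h}=(-i\xi)^{-\alpha}(i\xi)^{\alpha}\big(1+\ee(i\xi)^{1-2\alpha}\big)
=e^{i\pi\alpha\,{\rm sgn}\,\xi}+i\ee\xi|\xi|^{-2\alpha},
\]
and the real part of this is $\cos(\pi\alpha)=\sin(\pi H)$. \fin

In the rest of this section, integrands are $\R^m$-valued and have H\"older paths of
some order $\kappa>1-H$. All integrals are pathwise Young integrals.

\begin{lemma}\label{oneside}
If $u_r$ is $\F_r$-measurable for every $r\in[s,t]$, then for $\lambda,a>0$,
\[
\P\bigg(\Big|\int_s^t\langle u,\d N^+\rangle\Big|>\lambda,\ \|u\ch_{[s,t]}\|_\HH\leq a\bigg)
\leq2e^{-\lambda^2/(2a^2)}.
\]
The same holds for $N^-$ if $u_r$ is $\G_r$-measurable for every $r\in[s,t]$.
\end{lemma}

\noindent{\bf Proof.} Let $(t_i)$ be the uniform partition of $[s,t]$ with $n$ steps
of length $\delta$, and let $u^n=\sum_iu_{t_i}\ch_{[t_i,t_{i+1}[}$. By
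\eqref{kernels}, $I_+\ch_{[t_i,t_{i+1}]}$ vanishes before $t_i$. So $I_+u^n$ is
adapted to $(\F_r)$, and
\[
\sum_i\langle u_{t_i},N^+_{t_{i+1}}-N^+_{t_i}\rangle=\int_s^\infty\langle I_+u^n(r),\d W_r\rangle
\]
is the terminal value of a continuous local martingale with total quadratic
variation $\|u^n\|_\HH^2$. The exponential martingale inequality gives the claim for
$u^n$.

As $n\ra\infty$ the sums converge to the Young integral. Also $v=u^n-u\ch_{[s,t]}$
tends to $0$ in $\|\cdot\|_\HH$, path by path. For $H\geq1/2$ this follows from
\eqref{HLS}. For $H<1/2$ we have $\kappa>1/2$, whence
$\int|v(r+\tau)-v(r)|^2\,\d r\leq C\delta^{2\kappa}\min(\tau/\delta,1)$, and
\eqref{Gag} gives $\|v\|_\HH^2\leq C\delta^{2\kappa+2H-1}$. Apply Fatou's lemma with
$a'>a$ in place of $a$, and let $a'\downarrow a$. For $N^-$, use right-point sums
and the backward Brownian motion $\tilde W$. \fin

Let $\mu,\mu'$ be finite measures on a Borel set $E\subset\R^k$, and let
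$\Phi\colon\Omega\times E\ra E$ be measurable. A process $u_t(w,x)$, $t\in[0,1]$, is
called {\it two-sided adapted} if
\begin{itemize}
\item for $\mu$-almost every $x$, $u_t(\cdot,x)$ is $\F_t$-measurable for all $t$;
\item $u(w,x)=\check u(w,\Phi(w,x))$ for $\P\times\mu$-almost every $(w,x)$, where for
$\mu'$-almost every $y$, $\check u_t(\cdot,y)$ is $\G_t$-measurable for all $t$.
\end{itemize}
Both $u$ and $\check u$ are assumed to have H\"older paths as above. The example to
keep in mind is $u_t=f(X_t(x))$, with $\Phi=X_1$ and $\check u_t=f(X_{1,t}(y))$. A
measure $Q$ on $\Omega\times E$ is called {\it admissible} if $Q\leq\P\times\mu$ and
the image of $Q$ under $(w,x)\mapsto(w,\Phi(w,x))$ is at most $\P\times\mu'$. Put
$\mathfrak m=\mu(E)+\mu'(E)$.

\begin{theorem}\label{key}
Let $\ee\geq0$, let $u$ be two-sided adapted and let $Q$ be admissible. For
$0\leq s<t\leq1$ and $\lambda,a>0$,
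\[
Q\bigg(\Big|\int_s^t\langle u,\d B^\ee\rangle\Big|>\lambda,\ \|u\ch_{[s,t]}\|_\HH\leq a\bigg)
\leq2\,\mathfrak m\,\exp\bigg(-\frac{\lambda^2\sin^2(\pi H)}{2a^2}\bigg).
\]
\end{theorem}

\noindent{\bf Proof.} By \eqref{LZ}, on this set one of the two integrals
$\int_s^t\langle u,\d N^\pm\rangle$ exceeds $\lambda\sin(\pi H)$ in absolute value. For
$N^+$, use $Q\leq\P\times\mu$ and Lemma \ref{oneside} for each fixed $x$. The
integral against $N^-$ is defined pathwise, so it equals
$\int_s^t\langle\check u(w,y),\d N^-\rangle$ evaluated at $y=\Phi(w,x)$. We use the
bound on the image of $Q$, and Lemma \ref{oneside} for each fixed $y$. \fin

\begin{corollary}\label{chain}
Suppose in addition that $H\geq1/2$, $1/H<r\leq\infty$ and $0<\eta<H-1/r$. Then
\[
Q\bigg(\Big[\int_0^\cdot\langle u,\d B^\ee\rangle\Big]_\eta>\lambda,\ \|u\|_{L^r(0,1)}\leq a\bigg)
\leq C\,\mathfrak m\,e^{-c\lambda^2/a^2},
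\]
where $C,c>0$ depend only on $H,r,\eta$.
\end{corollary}

\noindent{\bf Proof.} We may assume $\lambda\geq a$. On this set, the increment of
the integral over some dyadic interval $I$ exceeds $c\lambda|I|^\eta$, while
$\|u\ch_I\|_\HH\leq Ca|I|^{H-1/r}$ by \eqref{HLS}. By Theorem \ref{key}, the measure
of the set is at most
$2\mathfrak m\sum_{k\geq0}2^k\exp\big(-c\lambda^2a^{-2}\,2^{2k(H-1/r-\eta)}\big)$. \fin

\section{$L^q$ estimate of the density and of the derivative}

In this section the coefficients are smooth and the driving path is $B^\ee$, with
$B^{\ee,0}_t=t$. We take $\ee=0$ if $H>1/2$, and $\ee>0$ if $H\leq1/2$. In both cases
the equation generates a flow of diffeomorphisms and the ordinary chain rule holds
\cite[Chapter 11]{FV}. No constant will depend on $\ee$.

Let $M$ be $\R^d$ or $\R^d\times S^{d-1}$, and let $\mu$ be a probability measure on
$M$ with $C^\infty$ positive density. Let $Y_t$ be a flow of diffeomorphisms of $M$
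solving $\d Y=\sum_{j=0}^m{\bf A}_j(Y)\,\d B^{\ee,j}$. The density $K_t$ of
$(Y_t^{-1})_\#\mu$ with respect to $\mu$ is given by
\[
\log K_t=\sum_{j=0}^m\int_0^t(\div_\mu{\bf A}_j)(Y_s)\,\d B^{\ee,j}_s,
\]
where $\div_\mu$ is the divergence relative to $\mu$.

\begin{proposition}\label{expo}
Let $Z$ be an $\R^k$-valued process whose coordinates include those of $Y$ and
$\log K$, and such that $\d Z=\sum_{j=0}^mF_j(Y)\,\d B^{\ee,j}$ with $C^\infty$
functions $F_j$. Assume that $|F_j|\leq L$ for all $j$. If $H<1/2$, assume also that
$|F_j(y)-F_j(y')|\leq L|y-y'|^\beta$ for $j\geq1$, where $1/(2H)-1<\beta\leq1$. Then
$S=\sup_{t\leq1}|Z_t-Z_0|$ satisfies, for every $q>0$,
\[
\E\int_Me^{qS}\,\d\mu\leq C(q,H,\beta,L,m,k).
\]
\end{proposition}

\noindent{\bf Proof.} Take $\Phi=Y_1$ and $\mu'=\mu$. Since $(Y_1)_\#(K_1\mu)=\mu$,
the measure $Q=\min(1,K_1)\,\P\times\mu$ is admissible. By Lemma \ref{decomp}, the
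integrand $u=(F_j^i(Y))_{1\leq j\leq m}$ of each coordinate $Z^i$ is two-sided
adapted. We claim that
\begin{equation}\label{tail}
Q(S>\lambda)\leq C\exp\big(-c\lambda^{\min(2,4H)}\big).
\end{equation}
This suffices, because $4H>1$ and $|\log K_1|\leq S$ give
$\E\int e^{qS}\,\d\mu\leq\int e^{(q+1)S}\,\d Q\leq C$.

For $H\geq1/2$, \eqref{tail} follows from Corollary \ref{chain} with $r=\infty$. Let
$H<1/2$, and choose $\eta<H$ such that $\beta\eta>1/2-H$. Write $Z_I$ for the
increment of $Z$ over an interval $I$. Let $P_n$ be the set on which
\[
|Z_I|\leq2^{-\eta(l-n)}\quad\mbox{for every }l\geq n\mbox{ and every dyadic interval }I
\mbox{ of length }2^{-l}.
\]
The sets $P_n$ increase. Their union has full measure, because $Z$ has $C^1$ paths.
On $P_n$, chaining gives $|Z_t-Z_s|\leq C(2^n|t-s|)^\eta$ for $|t-s|\leq2^{-n}$.
Hence $|u_t-u_s|\leq C\min\big(1,(2^n|t-s|)^{\beta\eta}\big)$ for all $s,t$. For any
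interval $I\subset[0,1]$, the function $v=u\ch_I$ therefore satisfies
\[
\int|v(r+\tau)-v(r)|^2\,\d r\leq C|I|\min\big(1,(2^n\tau)^{2\beta\eta}\big)+C\min(\tau,|I|).
\]
By \eqref{Gag} and the choice of $\eta$,
\begin{equation}\label{norm}
\|u\ch_I\|_\HH^2\leq C\big(|I|\,2^{(1-2H)n}+|I|^{2H}\big)\quad\mbox{on }P_n.
\end{equation}

On $P_n\setminus P_{n-1}$ there are $i\geq0$ and a dyadic interval $I$ of length
$2^{-(n-1+i)}$ with $|Z_I|>2^{-\eta i}$. For $n$ large in terms of $L$, the drift
contributes at most half of this amount. For such an interval, \eqref{norm} reads
$\|u\ch_I\|_\HH^2\leq C|I|^{2H}$. Theorem \ref{key} gives
\[
Q(P_n\setminus P_{n-1})\leq C\sum_{i\geq0}2^{n+i}\exp\big(-c\,2^{2Hn}\,2^{2(H-\eta)i}\big).
\]
Summing over $n$, we get $Q(P_n^c)\leq C\exp(-c\,2^{2Hn})$.

Finally, let $\lambda$ be large and choose $n$ with $2^n\leq\lambda^2<2^{n+1}$. On
$P_n$ we have $S\leq C+\max_i|Z_{i2^{-n}}-Z_0|$, and
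$\|u\ch_{[0,t]}\|_\HH^2\leq C\lambda^{2-4H}$ by \eqref{norm}. Applying Theorem
\ref{key} at the $2^n$ grid points,
\[
Q(S>\lambda)\leq Q(P_n^c)+C\lambda^2\exp\big(-c\lambda^2/\lambda^{2-4H}\big)
\leq C\exp(-c\lambda^{4H}).
\]
This proves \eqref{tail}. \fin

We now consider the following bound on the coefficients.

\medskip
\noindent{\bf Assumption (H).} $\|A_0\|_{\Lip^1}\leq L$ and
$\|A_j\|_{\Lip^\gamma}\leq L$ for $1\leq j\leq m$, where $\gamma=1$ if $H\geq1/2$, and
$1/(2H)<\gamma<2$ if $H<1/2$.

\begin{theorem}\label{deriv}
Under {\bf(H)}, for every $q\geq1$ and $z\in\R^d$,
\begin{equation}\label{grad}
\E\sup_{s,t\in[0,1]}\int_{|x-z|\leq2}|\nabla X_{s,t}(x)|^q\,\d x\leq C(q,H,\gamma,L,d,m).
\end{equation}
\end{theorem}

\noindent{\bf Proof.} By translation we may take $z=0$. Put
$\langle x\rangle=(1+|x|^2)^{1/2}$, $M=\R^d\times S^{d-1}$ and
$\d\mu=c\,e^{-\langle x\rangle}\,\d x\,\d v$. The maps
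\[
Y_t(x,v)=\bigg(X_t(x),\frac{\nabla X_t(x)v}{|\nabla X_t(x)v|}\bigg)
\]
form the flow of the vector fields
${\bf A}_j(x,v)=\big(A_j,\ \nabla A_j\,v-\langle v,\nabla A_j\,v\rangle v\big)$, and
\[
\div_\mu{\bf A}_j=2\,\div A_j-d\,\langle v,\nabla A_j\,v\rangle-\langle A_j,x\rangle/\langle x\rangle .
\]
Let $Z=\big(Y,\ \log K,\ \log|\nabla X\,v|,\ \log\det\nabla X\big)$. Its coefficients are
\[
F_j=\big({\bf A}_j,\ \div_\mu{\bf A}_j,\ \langle v,\nabla A_j\,v\rangle,\ \div A_j\big).
\]
They involve only $A_j$ and $\nabla A_j$, and they satisfy the hypotheses of
Proposition \ref{expo} with $\beta=\gamma-1$ and a constant $CL$.

For a matrix $G$ with positive determinant, the operator norm satisfies
$|G|^q\leq C\int|Gv|^q\,\d v$ and $|G^{-1}|\leq|G|^{d-1}/\det G$. Hence
\[
\Lambda(x)=\sup_{t\leq1}\max\big\{|\nabla X_t(x)|,\ |\nabla X_t(x)^{-1}|,\ e^{|X_t(x)-x|}\big\}
\]
satisfies $\E\int\Lambda^qe^{-|x|}\,\d x\leq C$ for each $q$. Since
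$X_{s,t}=X_t\circ X_s^{-1}$, the change of variables $y=X_s(x)$ gives, for all $s,t$,
\[
\int|\nabla X_{s,t}(y)|^qe^{-|y|}\,\d y\leq\int\Lambda(x)^{2q+d+1}e^{-|x|}\,\d x .
\]
The result follows. \fin

Since degenerate equations are allowed, stability in the coefficients is a special
case of regularity in the initial point.

\begin{corollary}\label{stab}
Let $(A_j)$ and $(\tilde A_j)$ satisfy {\bf(H)}, with flows $X$ and $\tilde X$. Suppose
that $\max_j\|A_j-\tilde A_j\|_\infty\leq\delta^\gamma$, where $0<\delta\leq1$. Then for
$q>d+1$ and $z\in\R^d$,
\begin{equation}\label{stability}
\E\sup_{s,t\in[0,1]}\ \sup_{|x-z|\leq1}|X_{s,t}(x)-\tilde X_{s,t}(x)|^q\leq C\,\delta^{q-d-1}.
\end{equation}
\end{corollary}

\noindent{\bf Proof.} Fix a smooth function $\chi$ with $\chi(0)=0$ and $\chi(1)=1$. Put
$D_j=\tilde A_j-A_j$, and define on $\R^{d+1}$
\[
\hat A_j(x,\theta)=\big(A_j(x)+\chi(\theta/\delta)D_j(x),\ 0\big).
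\]
For $j\geq1$, the function $\delta^{-\gamma}D_j(\delta\,\cdot)$ is bounded by $1$, and its
top-order seminorm in $\Lip^\gamma$ is at most $2L$. By interpolation it is bounded in
$\Lip^\gamma$, and so is $G(x,\theta)=\chi(\theta)\delta^{-\gamma}D_j(\delta x)$. The
rescaling $G\mapsto\delta^\gamma G(\cdot/\delta)$ does not increase the norm. The same
argument with exponent $1$ applies to $j=0$. So $(\hat A_j)$ satisfies {\bf(H)} with a
constant independent of $\delta$.

Its flow maps $(x,0)$ to $(X_{s,t}(x),0)$ and $(x,\delta)$ to
$(\tilde X_{s,t}(x),\delta)$. The claim follows from \eqref{grad} in dimension $d+1$ and
Morrey's inequality. \fin

\section{Flows of homeomorphisms and quasi-invariance}

We begin with a deterministic lemma.

\begin{lemma}\label{flow}
Let $X$ be a Sobolev flow.
\begin{enumerate}
\item[\rm(i)] The maps $X_{s,t}$ are homeomorphisms, H\"older continuous of every order
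$\theta<1$ on bounded sets, uniformly in $s,t$. The measure $(X_{s,t})_\#\Leb_d$ is
equivalent to $\Leb_d$, and its density $|\det\nabla X_{t,s}|$ belongs to
$L^q_{\rm loc}$ for all $q<\infty$.
\item[\rm(ii)] Let $Y$ be a continuous path on $[s,t]$ such that, for some $\kappa>1$,
\[
|Y_{r'}-X_{r,r'}(Y_r)|\leq C|r'-r|^\kappa\quad\mbox{whenever }s\leq r<r'\leq t.
\]
Then $Y_t=X_{s,t}(Y_s)$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} (i) The inverse of $X_{s,t}$ is $X_{t,s}$, and the H\"older bound
is Morrey's inequality. A continuous map in $W^{1,q}_{\rm loc}$ with $q>d$ sends null
sets to null sets and satisfies the area formula \cite{MaMi}. Apply this to $X_{s,t}$
and to $X_{t,s}$.

(ii) Put $f(r)=X_{r,t}(Y_r)$, and choose $\theta<1$ with $\theta\kappa>1$. Then
\[
|f(r')-f(r)|=\big|X_{r',t}(Y_{r'})-X_{r',t}(X_{r,r'}(Y_r))\big|\leq C|r'-r|^{\theta\kappa}.
\]
So $f$ is constant. \fin

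\begin{proposition}\label{constr}
Let $1/4<H<1$ and let $(A_j)$ satisfy {\bf(H)}, without being smooth. There is a random
Sobolev flow $X$ which is the limit, locally uniformly in probability, of the flows
driven by $B$ of any smooth coefficients that converge uniformly to $(A_j)$ and satisfy
{\bf(H)} with a common constant.
\end{proposition}

\noindent{\bf Proof.} The quantities under the expectations in \eqref{grad} and
\eqref{stability} are lower semicontinuous under locally uniform convergence. For
$H\leq1/2$, Lemma \ref{WZ} in the Appendix and Fatou's lemma thus extend both estimates
to $\ee=0$. So for every $H$ they hold for the flows driven by $B$.

Approximating sequences exist by mollification. By \eqref{stability}, their flows are
Cauchy and the limit $X$ does not depend on the sequence. Continuity and the flow
identities pass to the limit. Another use of Fatou's lemma gives \eqref{grad} for
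$X$. \fin

\noindent{\bf Proof of Theorem \ref{thA}.} Suppose first that the $A_j$ are bounded, and
fix $\eta\in\,]1/2,H[$. By Young's inequality, every solution $Y$ satisfies
\begin{equation}\label{euler}
\Big|Y_t-Y_s-\sum_{j=0}^mA_j(Y_s)(B^j_t-B^j_s)\Big|\leq C|t-s|^{2\eta},
\end{equation}
where $C$ depends only on $\eta$, $m$, $[B]_\eta$ and the norms $\|A_j\|_{\Lip^1}$.
Conversely, a path satisfying \eqref{euler} is a Young solution, as one sees by summing
over a partition.

The flows of the mollified coefficients satisfy \eqref{euler} with a common constant.
So the trajectories of the flow $X$ of Proposition \ref{constr} satisfy it too, and they
are solutions. If $Y$ is any solution, then \eqref{euler} applied to $Y$ and to $X$ gives
$|Y_{r'}-X_{r,r'}(Y_r)|\leq C|r'-r|^{2\eta}$. By Lemma \ref{flow}, $Y$ is a trajectory
of $X$. The exceptional event depends neither on $Y$ nor on the initial data.

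Now let the $A_j$ be globally Lipschitz. On an interval $I$ with endpoint $s$, Young's
inequality bounds the H\"older seminorm $[Y]_{\eta,I}$ of a solution by
$C\big(1+|Y_s|+|I|^\eta[Y]_{\eta,I}\big)$. Iterating over short intervals, forward or
backward, we get $\sup|Y|\leq C(1+|Y_s|)$. Here $C$ depends on the coefficients only
through their Lipschitz constants and their values at $0$. Let $\pi_R$ be the
projection onto $B(R)$, $R\in\mathbb N$. For initial points in a bounded set and $R$
large, the equations with coefficients $A_j$ and $A_j\circ\pi_R$ therefore have the same
solutions. This reduces the theorem to the bounded case. \fin

\noindent{\bf Proof of Theorem \ref{thB}.} After lowering $\gamma$ if necessary, (i) is
Proposition \ref{constr}.

For (ii), fix $\ee>0$. Flows of ordinary differential equations with uniformly Lipschitz
coefficients are stable under uniform convergence of the coefficients. So
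\eqref{stability} also holds for non-smooth coefficients, uniformly in $\ee$. Hence it
suffices to prove (ii) for smooth coefficients, and this is Lemma \ref{WZ}.

For (iii), choose $p$ with $1/H<p<\gamma+1$. Almost surely $(t,B_t)$ lifts to a geometric
rough path which is H\"older of order $1/p$. By \cite[Theorem 10.14 and Corollary
10.15]{FV}, for coefficients in $\Lip^\gamma$ solutions exist, and every solution
satisfies
\[
|Y_t-\mathcal E_{s,t}(Y_s)|\leq C|t-s|^{(\gamma+1)/p}.
\]
Here $\mathcal E_{s,t}$ is the Euler step of order $\lceil\gamma\rceil$, and $C$ is uniform
over bounded sets of $\Lip^\gamma$. The Euler step involves only derivatives of order less
than $\gamma$, which converge uniformly under mollification. So the trajectories of $X$
satisfy the same bound, and Lemma \ref{flow}(ii) applies. \fin

\noindent{\bf Proof of Theorem \ref{thC}.} We use coordinates $(\tau,y,z_0,z_1)$ on
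$\R^4$, and indices of $z$ are read modulo $2$. Put $\ell_k=2^{-k}$ and
$I_k=\,]1/(k+1),1/k[$, and let $I_k'$ be the middle third of $I_k$. Choose
$\chi_k\in C_c^\infty(I_k)$ equal to $1$ on $I_k'$, with
$|\chi_k^{(i)}|\leq Ck^{2i}$ for $i\leq2$. Choose a smooth $g$ with $g(0)=0$ and $g(z)=1$
for $|z|\geq1$. The $n$-th system is $\d\tau=\d t$, $\d y=\d B^3$ and, for $l=0,1$,
\[
\d z_l=\sum_{k\leq n,\ k\equiv l}\ell_k^\gamma\,\chi_k(\tau)\,g(z_{k+1}/\ell_k)
\big(\cos(y/\ell_k)\,\d B^1+\sin(y/\ell_k)\,\d B^2\big).
\]
The derivatives of order $i\leq2$ of the $k$-th term are $O(\ell_k^{\gamma-i})$, and the
terms have disjoint supports. So the coefficients are bounded in $\Lip^\gamma$ and converge
uniformly.

The solution started at $0$ has $z\equiv0$. Start instead at $x_n=(0,0,\ell_n,\ell_n)$.
Time runs through $I_n,I_{n-1},\ldots$, and during $I_k$ only $z_k$ among $z_0,z_1$
changes. Its increment is $g(z_{k+1}/\ell_k)\,\zeta_k$, where
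\[
\zeta_k=\int{\rm Re}f_k\,\d B^1+\int{\rm Im}f_k\,\d B^2,\qquad
f_k(t)=\ell_k^\gamma\chi_k(t)\,e^{iB^3_t/\ell_k}.
\]
These are Wiener integrals conditionally on $B^3$. Indeed, the recursion is exact for the
equation driven by $B^\ee$, and we may let $\ee\ra0$ by Lemma \ref{WZ}. The integrands
converge in every H\"older norm of order less than $H$, hence in $\|\cdot\|_\HH$ because
$H>1/2-H$. The integrals then converge in probability by \eqref{psi}.

Put $S_k=\ell_n+\sum_{k\leq l\leq n,\ l\equiv k}\zeta_l$. If $|S_l|\geq\ell_{l-1}$ for all
$k\leq l\leq n$, then downward induction shows that $z_k=S_k$ at time $1/k$. It remains
to bound $\P(|S_k|<\ell_{k-1})$ by a summable sequence which does not depend on $n$.

Choose $\theta\in\,]0,1[$ so small that $b:=1-\gamma+(1-\theta)(1/(2H)-1)>0$. For large
$k$, divide $I_k'$ into equal intervals $J$ of length $\delta$ comparable to
$\ell_k^{(1-\theta)/H}$. Let $U_J$ be the mean of $e^{iB^3/\ell_k}$ over $J$, and let $V_k$
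be the average of the numbers $|U_J|^2$. Given $B^3$, the variable $S_k$ is Gaussian.
Keeping only pairs of points in a common $J$ in \eqref{Gag}, its variance is at least
\[
c\,\ell_k^{2\gamma}\,\delta^{2H-2}\sum_J2\delta^2(1-|U_J|^2)
\geq c\,k^{-2}\,\ell_k^{2(1-b)}(1-V_k).
\]
On the other hand,
\[
\E|U_J|^2=\delta^{-2}\int_J\!\int_Je^{-c|t-s|^{2H}/\ell_k^2}\,\d s\,\d t\leq C\ell_k^{\theta/H}.
\]
Treating separately the event $V_k>1/2$, we get
$\P(|S_k|<\ell_{k-1})\leq C\ell_k^{\theta/H}+Ck\,\ell_k^b$. Choose $k_0$ so that these
bounds, for $k\geq k_0$, sum to less than $1/2$. The theorem holds with $t=1/k_0$ and
$c=\ell_{k_0}$. \fin

\section{The case of coefficients in Sobolev spaces}

From now on $H>1/2$ and $\ee=0$. We write $\Pi=\P\times\Leb_d$. Convergence in measure
means convergence in $\Pi$-measure on $\Omega\times B(R)$ for every $R$. For a bounded
measurable function $f$, we denote by $f^n$ its standard mollification at scale $1/n$.

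\begin{definition}\label{def}
A measurable map $X\colon\Omega\times\R^d\ra C([0,1],\R^d)$ with $X_0(x)=x$ is a
quasi-invariant flow if there are measurable maps $\check X$ and $J$ on
$\Omega\times\R^d$, with values in $C([0,1],\R^d)$ and $C([0,1],\,]0,\infty[)$
respectively, such that
\begin{enumerate}
\item[\rm(i)] $\Pi$-almost every path of $X$ and of $\check X$ is H\"older of every order
$\eta<H$;
\item[\rm(ii)] for almost every $x$ and all $t$, $X_t(\cdot,x)$ is measurable with respect to
the increments of $B$ on $[0,t]$, and $\check X_t(\cdot,x)$ with respect to those on $[t,1]$;
\item[\rm(iii)] $\Pi$-almost everywhere, $X_t(x)=\check X_t(X_1(x))$ for all $t$;
\item[\rm(iv)] for each $t$, almost surely $(X_t)_\#(J_t\,\Leb_d)=\Leb_d$.
\end{enumerate}
It solves \eqref{SDE} with bounded measurable coefficients if, $\Pi$-almost everywhere,
\[
X_t=x+\sum_{j=1}^m\int_0^tA_j(X_s)\,\d B^j_s+\int_0^tA_0(X_s)\,\d s\quad\mbox{for all }t,
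\]
the integrals being those of Lemma \ref{integral} below.
\end{definition}

Conditions (ii) and (iii) say that a trajectory can be computed from either end, as is the
case for any invertible flow. Condition (iv) says that $\Leb_d$ is quasi-invariant, with
Jacobian $J$. Set
\[
G_R(X)=\Big\{(w,x):\ \sup_t|X_t|\leq R,\ \sup_t|\log J_t|\leq R\Big\}.
\]
These sets increase to a set of full measure. By (iv), for $g\geq0$,
\begin{equation}\label{compr}
\int_{G_R(X)}g(w,X_t)\,\d\Pi\leq e^R\int_{\Omega\times B(R)}g\,\d\Pi .
\end{equation}
In particular $e^{-R}\ch_{G_R(X)}\Pi$ is admissible for $\Phi=X_1$ and
$\mu=\mu'=\Leb_d|_{B(R)}$.

\begin{lemma}\label{integral}
Let $X$ be a quasi-invariant flow, $1/2<\eta<H-1/r$ and $r<\infty$. For smooth $f$,
$\lambda,a>0$ and $1\leq j\leq m$,
\begin{equation}\label{Krylov}
\Pi\bigg(G_R(X)\cap\Big\{\Big[\int_0^\cdot f(X)\,\d B^j\Big]_\eta>\lambda\Big\}\bigg)
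\leq C_R\Big(e^{-c\lambda^2/a^2}+a^{-r}\|f\|^r_{L^r(B(R))}\Big),
\end{equation}
with constants independent of $X$. For bounded measurable $f$, the Young integrals
$\int_0^\cdot f^n(X)\,\d B^j$ converge in measure in $C^\eta([0,1])$. The limit is denoted
by $\int_0^\cdot f(X)\,\d B^j$.
\end{lemma}

\noindent{\bf Proof.} The process $f(X)$ is two-sided adapted. On the set where
$\|f(X)\|_{L^r(0,1)}\leq a$, apply Corollary \ref{chain}. On its complement, use
\eqref{compr} and Chebyshev's inequality. This proves \eqref{Krylov}. Applied to
$f^n-f^k$, it shows that the integrals are Cauchy. \fin

For smooth $f$ this integral is the Young integral. We now fix $(A_j)$ as in Theorem
\ref{thD}, and adapt the logarithmic estimate of \cite{CDL,Zhang,FLT}. The drift is treated
as in \cite{Jabin}. The new point is that we compare trajectories whose initial points are
at distance at most $\delta$. This costs a factor $\delta^{-d}$, which the Gaussian tail in
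Theorem \ref{key} absorbs.

\begin{proposition}\label{twopoint}
Let $R\geq1$ and $\kappa>0$. There is a function $\omega$, with $\omega(\delta)\ra0$ as
$\delta\ra0$, such that the following holds. Let $X$ and $\tilde X$ be quasi-invariant flows
solving \eqref{SDE} with bounded coefficients $(A_j')$ and $(\tilde A_j)$, all within
distance $\delta$ of $(A_j)$ in $L^{1/H}(B(R))$. Put
\[
\Gamma=\big\{(w,x,y):\ (w,x)\in G_R(X),\ (w,y)\in G_R(\tilde X),\ |x-y|\leq\delta\big\}.
\]
Then for every $t\in[0,1]$,
\[
(\P\times\Leb_{2d})\Big(\Gamma\cap\big\{|X_t(x)-\tilde X_t(y)|>\kappa\big\}\Big)
\leq\delta^d\,\omega(\delta).
\]
\end{proposition}

\noindent{\bf Proof.} Write $\Pi_2=\P\times\Leb_{2d}$ and
\[
D_s=X_s(x)-\tilde X_s(y),\qquad\varphi_s=\tfrac12\log(\delta^2+|D_s|^2),\qquad
u^j_s=\frac{\langle D_s,A_j'(X_s(x))-\tilde A_j(\tilde X_s(y))\rangle}{\delta^2+|D_s|^2}.
\]
Let $u=(u^1,\ldots,u^m)$, and let $u^{(n)}$ be defined like $u$ with $A_j'$ and $\tilde A_j$
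mollified. The chain rule for Young integrals, Lemma \ref{integral} and the continuity of
the Young integral give, almost everywhere along a subsequence,
\[
\varphi_t-\varphi_0=\mathcal I+\int_0^tu^0_s\,\d s,\qquad
\mathcal I=\lim_n\int_0^t\langle u^{(n)},\d B\rangle .
\]
By \eqref{compr} we may also assume that $u^{(n)}\ra u$ in $L^{1/H}(0,1)$ almost everywhere.

Each $u^{(n)}$ is two-sided adapted on $\R^{2d}$, with $\Phi=(X_1,\tilde X_1)$. By
\eqref{compr} and (iv), the measure $e^{-2R}\ch_\Gamma\,\Pi_2$ is admissible for
$\mu=\mu'=\Leb_{2d}|_{B(R)\times B(R)}$. Theorem \ref{key}, \eqref{HLS} and Fatou's lemma give
\begin{equation}\label{a}
\Pi_2\big(\Gamma\cap\{|\mathcal I|>\lambda/2,\ \|u\|_{L^{1/H}(0,1)}\leq a\}\big)
\leq C\,e^{-c\lambda^2/a^2}.
\end{equation}
Here and below, constants may depend on $R$ and $(A_j)$.

Recall the Riesz potential estimate: for $f\in W^{1,1}_{\rm loc}$ and $x,y$ outside a null set,
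\begin{equation}\label{Riesz}
|f(x)-f(y)|\leq C\sum_{x'\in\{x,y\}}\ \int_{|z-x'|\leq2|x-y|}\frac{|\nabla f(z)|}{|z-x'|^{d-1}}\,\d z .
\end{equation}
For $x,y\in B(R)$, the right side is at most
$C|x-y|\big(M_{4R}|\nabla f|(x)+M_{4R}|\nabla f|(y)\big)$, where $M_{4R}$ is the local maximal
function (see the Appendix of \cite{FLT}). So, almost everywhere on $\Gamma$ and for almost
every $s$, we have $|u^j_s|\leq g_j(X_s(x))+g_j(\tilde X_s(y))$ for $j\geq1$, with
\[
g_j=C\,M_{4R}|\nabla A_j|+\delta^{-1}\big(|A_j'-A_j|+|\tilde A_j-A_j|\big).
\]
Since $1/H>1$, the maximal inequality bounds $g_j$ in $L^{1/H}(B(R))$, uniformly in $\delta$.
Each of the two terms depends on only one of $x,y$. Integrating the other variable over a
ball of radius $\delta$ and using \eqref{compr}, we get
\begin{equation}\label{b}
\Pi_2\big(\Gamma\cap\{\|u\|_{L^{1/H}(0,1)}>a\}\big)\leq C\,\delta^d\,a^{-1/H}.
\end{equation}

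For the drift, put $\Lambda=|\log\delta|^{1/2}$ and $\rho=(|\nabla A_0|-\Lambda)_+$. By
\eqref{Riesz}, $|u^0_s|\leq g_0(X_s(x))+g_0(\tilde X_s(y))$, where
\[
g_0(x)=C\Lambda+C\int_{|z-x|\leq4R}\frac{\rho(z)\,\d z}{|z-x|^{d-1}(\delta+|z-x|)}
+\delta^{-1}\big(|A_0'-A_0|+|\tilde A_0-A_0|\big)(x).
\]
We have $\|g_0\|_{L^1(B(R))}\leq C\big(1+\Lambda+\|\rho\|_{L^1(B(5R))}|\log\delta|\big)
=o(|\log\delta|)$. Therefore
\begin{equation}\label{c}
\Pi_2\bigg(\Gamma\cap\Big\{\int_0^1|u^0_s|\,\d s>\lambda/2\Big\}\bigg)
\leq\delta^d\,\frac{o(|\log\delta|)}{\lambda}.
\end{equation}

On the set to be estimated, $\varphi_t-\varphi_0>\lambda:=\log(\kappa/(2\delta))$. Take
$a=\lambda^{1/4}$. Then the right sides of \eqref{a}, \eqref{b} and \eqref{c} are all
$o(\delta^d)$. \fin

\noindent{\bf Proof of Theorem \ref{thD}.} {\it Step 1: uniqueness.} Let $X$ and $\tilde X$ be
as in Proposition \ref{twopoint}, with $\delta\leq1$. If $|X_t(x)-\tilde X_t(x)|>2\kappa$,
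then for every $y$ one of $|X_t(x)-\tilde X_t(y)|$ and $|\tilde X_t(x)-\tilde X_t(y)|$ exceeds
$\kappa$. Average over $y$ with $|y-x|\leq\delta$, and apply the proposition to the pairs
$(X,\tilde X)$ and $(\tilde X,\tilde X)$. With $E=\Omega\times B(R_0+1)$, we obtain
\begin{equation}\label{compare}
\Pi\big(|x|\leq R_0,\ |X_t-\tilde X_t|>2\kappa\big)
\leq C\omega(\delta)+\Pi\big(E\setminus G_R(X)\big)+2\,\Pi\big(E\setminus G_R(\tilde X)\big).
\end{equation}
If both flows solve the equation with coefficients $(A_j)$, let $\delta\ra0$ and then
$R\ra\infty$. This proves uniqueness.

{\it Step 2: convergence of the approximations.} Let $X^n$ be the flow of $(A_j^n)$ and put
$J^n=\det\nabla X^n$. It is a quasi-invariant flow, with $\check X^n_t=X^n_{1,t}$. The fields
$A^n_j$ and their divergences are uniformly bounded. So Proposition \ref{expo} applies with
$M=\R^d$, $\d\mu=c\,e^{-\langle x\rangle}\d x$ and $Z=(X^n,\log K^n,\log J^n)$. For
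$S^n=\sup_t\big(|X^n_t-x|+|\log J^n_t|\big)$ it gives
\begin{equation}\label{unif}
\sup_n\E\int e^{qS^n}\,\d\mu<\infty\quad\mbox{for all }q.
\end{equation}
Hence $\sup_n\Pi(E\setminus G_R(X^n))\ra0$ as $R\ra\infty$. By \eqref{compare}, $(X^n_t)$ is
Cauchy in measure for each $t$. By \eqref{Krylov}, $[X^n]_\eta$ is bounded in measure for every
$\eta<H$. By interpolation, $X^n$ converges in measure in $C^\eta([0,1])$ for every $\eta<H$.
Call the limit $X$. It satisfies the parts of (i) and (ii) that concern $X$.

{\it Step 3: convergence of the integrals.} Let $f$ be bounded and measurable, and
$0\leq j\leq m$. By \eqref{Krylov}, or by \eqref{compr} if $j=0$, the integrals
$\int_0^\cdot(f^n-f^k)(X^n)\,\d B^j$ tend to $0$ in measure, uniformly on $[0,1]$, as
$n,k\ra\infty$. For fixed $k$, $\int_0^\cdot f^k(X^n)\,\d B^j$ converges to
$\int_0^\cdot f^k(X)\,\d B^j$ by continuity of the Young integral. Therefore the two limits in
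measure
\begin{equation}\label{double}
\lim_n\int_0^\cdot f^n(X^n)\,\d B^j=\lim_k\int_0^\cdot f^k(X)\,\d B^j
\end{equation}
exist and are equal. Taking $f=\div A_j$, we see that $\log J^n$ converges in measure in
$C([0,1])$. Call the limit $\log J$.

{\it Step 4: quasi-invariance.} For $\phi\in C_c(\R^d)$ we have
$\int\phi(X^n_t)J^n_t\,\d x=\int\phi\,\d x$. Since $\phi(X^n_t)\neq0$ forces
$|x|\leq C+S^n$, we have $|\phi(X^n_t)|J^n_te^{\langle x\rangle}\leq Ce^{2S^n}$. By
\eqref{unif}, these functions are uniformly integrable for $\P\times\mu$. Passing to the limit
gives (iv).

{\it Step 5: the backward flow.} The process $t\mapsto\check X^n_{1-t}$ is the flow driven by
the fBm $B_{1-t}-B_1$, with drift $-A^n_0$. By Step 2, $\check X^n$ converges in measure to a
map $\check X$ satisfying (i) and (ii). By \eqref{compr} and \eqref{unif},
$\check X^n(X_1^n)-\check X(X^n_1)\ra0$ in measure. Approximating $\check X$ in measure by maps
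that are continuous in the space variable, and using \eqref{compr} for $X^n$ and for $X$, we
also get $\check X(X^n_1)\ra\check X(X_1)$. Thus the identity $X^n=\check X^n(X_1^n)$ yields
(iii).

So $X$ is a quasi-invariant flow. By \eqref{double} with $f=A_j$, it solves \eqref{SDE}. \fin

\section{Appendix}

We check that $B^\ee$ approximates $B$ in the rough path sense. We use three results from
\cite{FV}; see \cite{FVnote} for the relation between the two notions of two-dimensional
variation that occur there.
\begin{enumerate}
\item[(a)] For $H\leq1/2$, the covariance of fBm has finite two-dimensional
$1/(2H)$-variation on compact squares (Proposition 15.5).
\item[(b)] Let $(B,B^\ee)$ be continuous centered Gaussian processes with independent pairs of
coordinates. Suppose that their joint covariances have uniformly bounded $\varrho$-variation
on $[0,1]^2$ for some $\varrho<2$, and that $\sup_t\E|B_t-B_t^\ee|^2\ra0$. Then the canonical
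lift of $B^\ee$ converges in probability to that of $B$, in $p$-variation, for $p>2\varrho$
(Theorem 15.37).
\item[(c)] For smooth coefficients, the flow of a rough differential equation and its inverse
depend continuously on the rough path, locally uniformly (Chapter 11).
\end{enumerate}

\begin{lemma}\label{WZ}
Let $1/4<H\leq1/2$ and let the coefficients be smooth. As $\ee\ra0$, the flow driven by
$B^\ee$ converges to the flow of \eqref{SDE}, locally uniformly in $(s,t,x)$, in probability.
\end{lemma}

\noindent{\bf Proof.} By (c), it suffices to verify the hypotheses of (b) with
$\varrho=1/(2H)$. By \eqref{psi} and dominated convergence,
\[
\sup_{t\leq1}\E|B_t-B^\ee_t|^2\leq C\int\min(1,\xi^{-2})\,|\xi|^{1-2H}\,|1-\psi_\ee(i\xi)|^2\,\d\xi\ra0 .
\]
Since $1-2\alpha\geq1$, the function $\xi\mapsto\psi_1(i\xi)$ and its derivative are square
integrable. It is therefore the Fourier transform of an integrable function $k_1$. By scaling,
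$\psi_\ee(i\xi)=\hat k_\ee(\xi)$ with $\|k_\ee\|_{L^1}=\|k_1\|_{L^1}$, and
\[
B^\ee_t-B^\ee_s=\int k_\ee(r)\,(B_{t-r}-B_{s-r})\,\d r\quad\mbox{in }L^2(\P).
\]
So every covariance involving $B$ and $B^\ee$ is an integral of the functions
$R_r(s,t)=\E[(B^1_{s+r}-B^1_r)B^1_t]$ against a signed measure in $r$, whose total variation is
bounded independently of $\ee$.

The $\varrho$-variation is a seminorm, so it remains to bound that of $R_r$ on $[0,1]^2$,
uniformly in $r$. For $|r|\leq2$ this follows from (a) and the stationarity of increments. For
$|r|>2$, the mixed derivative $\partial_s\partial_tR_r=c\,|s+r-t|^{2H-2}$ is bounded. \fin

\end{document}
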